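\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Geometric R\'emond Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\T{\mathbf{T}}
\def\hZ{\widehat{\mathbf{Z}}}
\def\hh{\hat{h}}
\def\sat{\Gamma_{\mathrm{sat}}}
\def\tors{A_{\mathrm{tors}}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\su{\mathsf{u}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The geometric R\'emond conjecture]{The geometric R\'emond conjecture for totally degenerate abelian varieties}
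\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the function field analogue of R\'emond's conjecture on small points in division fields, in characteristic zero, for every abelian variety that is totally degenerate at some place.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The geometric R\'emond conjecture}

\subsubsection{Heights and division fields}
Throughout, $K=k(B)$ is the function field of a polarized normal projective variety $B$ of positive dimension, over an algebraically closed field $k$ of characteristic $0$. We consider an abelian variety $A/K$ of dimension $g$, with the N\'eron--Tate height $\hh$ attached to a symmetric ample line bundle $L$. We call $A$ {\bf totally degenerate} at a place $v$ if, after a finite extension of $K$, it has toric reduction above $v$.

Given a subgroup $\Gamma\subset A(\overline K)$ of finite rank, its {\bf saturation} is
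\begin{equation}
\sat=\{P\in A(\overline K)\;:\; nP\in \End(A_{\overline K})\cdot\Gamma \text{ for some } n\geq 1\}.
\end{equation}
Its {\bf division field} is $K(\sat)$. For $\Gamma=0$ this is the torsion field $K(\tors)$.

\subsubsection{R\'emond's conjecture}
When $\Gamma$ has positive rank, $\sat$ contains points of arbitrarily small positive height. Over number fields, R\'emond predicted that the division field carries no other small points \cite[Conjecture 3.4]{Rem}. This is the degree one form of his generalized Lehmer conjecture; see \cite[Conjecture 1]{CD}. Its transcription to function fields reads as follows.

\begin{conj}
Suppose that $A_{\overline K}$ has trivial $\overline K/k$-trace. For every subgroup $\Gamma\subset A(\overline K)$ of finite rank, $\hh$ has a positive lower bound on $A(K(\sat))\setminus\sat$.
\end{conj}

A totally degenerate abelian variety has trivial trace, and we settle the conjecture for these varieties.

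\begin{thmA}
Let $A$ be totally degenerate at some place of $K$, and let $\Gamma\subset A(\overline K)$ be a subgroup of finite rank. There is a constant $c>0$ such that
\[
\hh(P)\geq c\quad\text{for all } P\in A(K(\sat))\setminus \sat .
\]
In particular, the non-torsion points of $A(K(\tors))$ have height bounded away from zero.
\end{thmA}

No condition is imposed on the dimension, the endomorphisms or the monodromy of $A$; the monodromy group may have infinite index in the integer points of its Zariski closure. The theorem applies, for instance, to the Jacobian of any curve with a semistable fiber whose components are all rational. By an observation of Pottmeyer \cite{Pot}, it implies that $A(K(\sat))/\sat$ is a free abelian group, since the quotient norm of $\hh^{1/2}$ is discrete \cite{Ste}.

The proof gives no explicit value of $c$. It also uses total degeneration in an essential way, so it leaves the conjecture open for other abelian varieties.

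\subsubsection{Historical note}
Over number fields, the case $\Gamma=0$ is due to Amoroso and Zannier for tori \cite{AZ}, following Amoroso and Dvornicich \cite{AD}, and to Baker and Silverman for abelian varieties with complex multiplication \cite{BS}. Habegger treated $\Q(E_{\mathrm{tors}})$ for elliptic curves $E/\Q$ \cite{Hab}. In positive rank there are results for subfields in which one divides by finitely many primes only; see Amoroso \cite{Amo}, and Conti, Del Corso, Plessis and Terracini \cite{CDPT}. The freeness statement above was proved over number fields by Pottmeyer for $\mathbf G_m$ \cite{Pot} and by Checcoli and Dill for abelian varieties \cite{CD}.

Over function fields, Gubler proved the Bogomolov conjecture under the hypothesis of Theorem~A \cite{Gub}; the general case is due to Cantat, Gao, Habegger and Xie in characteristic $0$ \cite{CGHX}, and to Xie and Yuan \cite{XY}. Lower bounds for the height of a single point were obtained by Silverman \cite{Sil} and Looper \cite{Loo}; see also \cite{LS}. These bounds tend to zero with the degree of the point, so they give no gap in an infinite extension. We know of no published case of the conjecture above.

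\subsection{An overview of the proof of Theorem~A}

\subsubsection{Notation}\label{par:notation}
We are free to change $L$, to replace $A$ by an isogenous variety, and to replace $K$ by a finite extension. Cutting $B$ by generic hyperplanes preserves heights and total degeneration \cite[14.5.8]{BG}. So we take $B$ to be a smooth projective curve. We assume that $A$ is principally polarized, has split toric reduction at $v\in B$, and has all its endomorphisms defined over $K$. We let $L$ be the fourth power of a symmetric line bundle defining the polarization.

The $\End(A)\otimes\Q$-module $A(\overline K)\otimes \Q$ is semisimple, and it contains each simple module with infinite multiplicity \cite{FJ}. Hence $\sat\otimes\Q$ lies in a free submodule with a finite basis $Q_1,\dots,Q_s$; we take $s=0$ if $\Gamma$ has rank $0$. We may assume that the $Q_l$ are $K$-rational and reduce to the identity component at $v$. Put $Q=(Q_1,\dots,Q_s)$ and
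\begin{equation}
K_n=K(A[n],Q/n),\qquad K_\infty=\textstyle\bigcup_n K_n\supset K(\sat).
\end{equation}

By the Lang--N\'eron theorem \cite[Chapter 6]{Lan}, each $A(K_n)$ is finitely generated and does not grow when $k$ is enlarged, and points of height $0$ are torsion. We may therefore assume that $k=\overline{k_0}\subset\C$, where $k_0$ is a finitely generated field over which all the data are defined. Set
\begin{equation}
\Pi=\Gal(K_\infty/k_0(B)),\qquad G=\Gal(K_\infty/K),\qquad G_n=\Gal(K_n/K).
\end{equation}
The group $G$ is normal in $\Pi$, and $\Pi$ preserves $\hh$. Compact groups carry their Haar probability measure.

Let $B^o\subset B$ be a dense open set over which $A$ extends to an abelian scheme, embedded by $L$ in a trivial projective bundle. Let $C_n\to B$ be the cover with function field $K_n$; it is \'etale over $B^o$. We write $\pi_1$ for the fundamental group of $B^o(\C)$.

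We view $\Z_p$ as an ideal of $\hZ$. \emph{The constants implied by $\ll$, and the positive integers denoted $m,m_0,m_1,\dots$, never depend on the point $P$, the level $n$ or the prime $p$.}

\subsubsection{The main ingredients}
To each $P\in A(K_\infty)$ we attach limit Betti coordinates $\beta(P)\in\R^{2g}/\Z^{2g}$ at $v$. Half of these coordinates record the valuation of $P$ in the Mumford uniformization, and we denote this algebraic part by $\xi(P)$. By Gubler's theorems, a small point is torsion as soon as $\xi$ is small on most of its conjugates.

The {\bf first step} gives two symmetries of a small point, both valid on average over its conjugates. The map $\beta$ is almost equivariant under the topological monodromy (Theorem~B); this comes from the Betti form. The map $\xi$ is almost invariant under the monodromy of a $p$-adic disc around $v$, for every $p$ (Theorem~C). The second group is large because the periods of $A$ are multiplicatively as independent as they can be.

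The {\bf second step} combines these symmetries with the action of $\Gal(k/k_0)$. For each $p$, it produces homotheties that act on $\xi(P)$ as if $P$ were torsion. Homotheties are central, so this local information spreads to all conjugates; that use of the center goes back to \cite{AD,Hab,ADZ}. Gubler's theorems then turn approximate relations into exact ones, one prime at a time, so that errors do not accumulate over the primes.

\section{The degenerate fiber}

\subsection{Uniformization}\label{par:unif}
Fix a uniformizer $t\in k_0(B)$ at $v$, and embed $K_\infty$ in the field of Puiseux series in $t$ over $k$. Write $e(z)=\exp(2\pi i z)$ and $t^{1/n}=e(\tau/n)$. Near $v$ we have Mumford's uniformization $A=\mathbf G_m^g/q^{\Z^g}$, where $q$ is a symmetric matrix with entries in $k_0((t))^\times$ \cite[Chapter III]{FC}. The matrix $S=\mathrm{ord}_t(q)$ is positive definite. Over $\C$, on a half-plane $\im\tau\geq T_0>0$, this becomes
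\begin{equation}
A_\tau=\C^g/(\Z^g+\Omega(\tau)\Z^g),\qquad q=e(\Omega),
\end{equation}
where $\Omega(\tau)-\tau S$ is holomorphic in $t$. The eigenvalues of $\im\Omega$ are comparable to $\im\tau$.

The {\bf Betti coordinates} of $x+\Omega y$ are $(x,y)\in\T:=\R^{2g}/\Z^{2g}$. We denote by $|\cdot|$ the distance to $0$ in $\T$ for the supremum norm. Put $\Lambda=\Z^{2g}$ and $V=\Q^{2g}$. Betti coordinates identify $\tors$ with $V/\Lambda$, which gives a representation $\rho\colon\Pi\to\GL(\Lambda\otimes\hZ)$.

Analytic continuation maps $\pi_1$ to $G$, and $\rho(\pi_1)\subset \GL(\Lambda)$ is the monodromy group. The loop $u\colon\tau\mapsto\tau+1$ acts by $1+N$, where $N(x,y)=(Sy,0)$. The subspace $W=\{y=0\}\subset V$ is both the kernel and the image of $N$. For $\gamma\in\pi_1$ we set
\begin{equation}
u_\gamma=\gamma u\gamma^{-1},\qquad N_\gamma=\rho(\gamma)N\rho(\gamma)^{-1},\qquad W_\gamma=\rho(\gamma)W.
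\end{equation}
We call $\gamma$ {\bf transverse} if $W_\gamma\cap W=0$. In that case $\gamma^{-1}$ is also transverse, and $W_\gamma=\{x+\Omega_\gamma y=0\}$ for a rational matrix $\Omega_\gamma$.

Let $z_l$ be a logarithm of $Q_l$ that is holomorphic in $t$, and form the $g\times(g+s)$ matrix $\widetilde\Omega=(\Omega,z_1,\dots,z_s)$. The field $K_\infty$ is generated by the {\bf division points} $x+\widetilde\Omega y$, with $x\in(\Q/\Z)^g$ and $y\in\Q^{g+s}$. If $X$ is a $g\times(g+s)$ matrix over $\hZ$, we denote by $\su(X)$ the permutation
\begin{equation}
(x,y)\longmapsto(x+Xy,\,y)
\end{equation}
of these points. We write $\su(X)\in G$ when it is induced by an element of $G$.

\subsection{Limit Betti coordinates}
Let $P\in A(K_n)$. It defines a holomorphic section over $\im\tau\geq T_0$. If $z$ is a logarithm of this section, then $e(z)$ is meromorphic in $t^{1/n}$. So there are unique $y\in\Q^g$ and $x\in\R^g$ such that
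\begin{equation}
\psi_P=z-x-\Omega y
\end{equation}
is a holomorphic function of $t^{1/n}$ whose value at $0$ is purely imaginary. We put
\begin{equation}
\beta(P)=(x,y)\in\T,\qquad y(P)=y\in(\Q/\Z)^g,\qquad \xi(P)=N\beta(P).
\end{equation}
These are homomorphisms on $A(K_\infty)$. For a torsion point, $\beta$ gives the usual Betti coordinates. The map $\xi$ takes its values in the torsion group $W/(W\cap\Lambda)$.

We denote composition by juxtaposition, so that $\beta\lambda$ is the map $P\mapsto\beta(\lambda P)$. From the definitions, $\psi_{uP}(\tau)=\psi_P(\tau+1)$ and
\begin{equation}\label{eq:exact}
\beta u^j=\beta+j\xi\qquad(j\in\hZ).
\end{equation}

The group $\Gal(k/k_0)$ acts on the coefficients of Puiseux series, and this embeds it in $\Pi$. Since $\xi(P)$ is the vector of $t$-adic orders of $e(z)$ modulo $\Z^g$, we have
\begin{equation}\label{eq:decomp}
\xi\delta=\xi\qquad(\delta\in\Gal(k/k_0)).
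\end{equation}

\subsection{The span of the periods}

\begin{lem}\label{lem:span}
\begin{enumerate}
\item Given finitely many subspaces $W_{\gamma_i}$, some $W_\gamma$ is complementary to all of them.
\item The matrices $\Omega(\tau)$ and the matrices $\Omega_\gamma$, for $\gamma$ transverse, have the same complex affine span.
\item An endomorphism of $\Lambda$ that preserves every $W_\gamma$ comes from $\End(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F_\tau=\{x+\Omega(\tau)y=0\}\subset V_\C$ be the Hodge subspace, and let $Z$ be the Zariski closure of the $F_\tau$ in the Grassmannian. By analytic continuation, $Z$ is irreducible and invariant under monodromy. It contains $W=\lim_{\tau\to i\infty}F_\tau$, hence all the $W_\gamma$. The three assertions follow once we know that the $W_\gamma$ are Zariski dense in $Z$.

For $d\geq1$, the variation $\mathrm{Sym}^d(\bigwedge^gV_\C)$ is a direct sum of complex subvariations that are irreducible as local systems \cite[1.13]{Del}. Its top Hodge piece is the line $(\bigwedge^gF_\tau)^d$, so this line lies in one summand. That summand contains the limit $(\bigwedge^gW)^d$. Being irreducible, it is spanned by the lines $(\bigwedge^gW_\gamma)^d$. Thus a form of degree $d$ in the Pl\"ucker coordinates that vanishes at all the $W_\gamma$ also vanishes at $F_\tau$.
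\end{proof}

Fix a transverse $\gamma_0$. Let $\cR$ be the lattice of integer matrices in the $\Q$-span of the differences $\Omega_\gamma-\Omega_{\gamma_0}$. Put $\widetilde\cR=\cR\oplus \mathrm{M}_{g\times s}(\Z)$, and choose a basis $X_1,\dots,X_r$ of $\widetilde\cR$. By Lemma~\ref{lem:span}(2) we can write
\begin{equation}\label{eq:phi}
\widetilde\Omega(\tau)=(\Omega_{\gamma_0},0)+\sum_{i=1}^r\varphi_i(\tau)X_i,\qquad f_i:=e(\varphi_i).
\end{equation}
The lattice $\widetilde\cR$ is saturated, so each $f_i$ is a root of unity times a monomial in the entries of $e(\widetilde\Omega)$. After a finite extension of $k_0$, the $f_i$ lie in $k_0((t))^\times$.

The next lemma is a standard consequence of geometric Kummer theory (compare \cite{And}).

\begin{lem}\label{lem:indep}
The functions $1,\varphi_1,\dots,\varphi_r$ are linearly independent over $\C$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:span}(2), it suffices to show that an affine relation among the entries of $\widetilde\Omega(\tau)$ cannot involve the $z_l$.

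The logarithms of the $Q_l$ define an extension of local systems $0\to V\to\widetilde V\to\Q^s\to0$. Let $\widetilde{\mathbf G}$ and $\mathbf G$ be the Zariski closures of the monodromy groups of $\widetilde V$ and $V$. The representation $V$ is semisimple \cite{Del}, so $\mathbf G$ is reductive. The kernel $U$ of $\widetilde{\mathbf G}\to\mathbf G$ is a subrepresentation of $V^s$.

Suppose that $U\neq V^s$. Then $U$ is killed by a non-zero equivariant map $\alpha\colon\Lambda^s\to\Lambda$. Its components commute with every $N_\gamma$, so $\alpha\in\Hom(A^s,A)$ by Lemma~\ref{lem:span}(3). The class of $\alpha(Q)$ in $H^1(\pi_1,V)$ comes from the reductive group $\mathbf G$, hence vanishes. A multiple of $\alpha(Q)$ therefore has a single-valued logarithm, and so it is divisible by every integer in $A(K)$. As $A(K)$ is finitely generated, $\alpha(Q)$ is torsion. This contradicts the choice of $Q$.

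So $U=V^s$. The Zariski closure of the family of subspaces $\{x+\widetilde\Omega(\tau)y=0\}$ of $\widetilde V_\C$ is invariant under $\widetilde{\mathbf G}$. It is thus invariant under all translations of the columns $z_l$, which proves the claim.
\end{proof}

\subsection{Gubler's theorems}
We use the following two results for totally degenerate abelian varieties \cite[Theorem 1.1 and \S5]{Gub}. First, a subvariety on which the points of height at most $\epsilon$ are Zariski dense for every $\epsilon>0$ is a torsion translate of an abelian subvariety. Second, along a generic sequence of points whose heights tend to $0$, the values of $y$ on the Galois orbits equidistribute towards the Haar measure of the real torus.

\begin{lem}\label{lem:gubler}
There are $\epsilon_0>0$ and $m_0\geq1$ with the following property. If $R\in A(K_\infty)$ satisfies $\hh(R)<\epsilon_0$ and $\int_G|\xi(\sigma R)|\,d\sigma<\epsilon_0$, then $m_0R=0$.
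\end{lem}

\begin{proof}
It is enough to show that only finitely many $R$ satisfy these inequalities for some $\epsilon_0$, because we can then decrease $\epsilon_0$ until they all have height $0$.

Otherwise there is a sequence of distinct points along which both quantities tend to $0$. After extraction, their images in some simple quotient of $A$ are distinct. This quotient is totally degenerate, and the first result shows that the images form a generic sequence. On the other hand, the values $y(\sigma R)$ concentrate on the finite set $\{y: Sy=0\}$. The corresponding values for the quotient also concentrate on a finite set, against the second result.
\end{proof}

We shall combine this lemma with the parallelogram law. For $\lambda,\lambda',\lambda''\in\Pi$, the three points $\lambda P$, $\lambda'P$, $\lambda''P$ have the same height, so
\begin{equation}\label{eq:convex}
(\lambda'+\lambda''-2\lambda)P\in\tors\quad\Longrightarrow\quad(\lambda'-\lambda)P\in\tors.
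\end{equation}

\section{The canonical height and the monodromy}

\subsection{Approximate identities}
For homomorphisms $\alpha,\alpha'\colon A(K_\infty)\to\T$, we write $\alpha\approx\alpha'$ if
\begin{equation}
\int_G|\alpha(\sigma P)-\alpha'(\sigma P)|\,d\sigma\ll\hh(P)^{1/4}\quad\text{for all }P\in A(K_\infty).
\end{equation}
The implied constant may depend on finitely many fixed elements of $\pi_1$, but on no other parameter. The condition is empty for $\hh(P)\geq1$.

The relation $\approx$ is compatible with sums of bounded length and with composition on the left by a fixed integer matrix. It is also compatible with composition on the right by any element of $\Pi$, with the same constant, because $G$ is normal in $\Pi$ and $\hh$ is $\Pi$-invariant.

\subsection{The topological monodromy}

\begin{thmB}
For each $\gamma\in\pi_1$ we have $\beta\gamma\approx\rho(\gamma)\beta$.
\end{thmB}

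\begin{proof}
Let $\omega$ be the Betti form of $L$ \cite{Mok}. It is a semi-positive $(1,1)$-form with constant coefficients in Betti coordinates. On our half-plane it is a positive multiple of $dd^c\big({}^{\mathsf t}(\im z)(\im\Omega)^{-1}\im z\big)$.

The Fubini--Study form differs from $\omega$ by $dd^c$ of a smooth function, and $[j]^*\omega=j^2\omega$. Pulling back by $jP$, dividing by $j^2$ and letting $j\to\infty$, as in \cite[\S3]{CGHX}, we get
\begin{equation}\label{eq:area}
\int_{C_n|_{B^o}}P^*\omega\ll|G_n|\,\hh(P)\qquad(P\in A(K_n)).
\end{equation}
Let $\beta_0(P)$ denote the Betti coordinates of $P$ at the point $\tau_0=i(T_0+1)$. We show that $\beta_0\gamma\approx\rho(\gamma)\beta_0$ and that $\beta_0\approx\beta$.

\emph{Along a path.} Let $D'\Subset D$ be relatively compact coordinate discs in the universal cover of $B^o(\C)$. Let $w\colon D\to\R^{2g}$ be a lift of the Betti coordinates of $P$. Since $P$ is holomorphic, $\int_D|dw|^2\ll\int_DP^*\omega$. Let $\bar w$ be the mean of $w$. The section with constant Betti coordinates $\bar w$ is holomorphic. Apply the Poincar\'e inequality to $w-\bar w$, and then the mean value inequality to the holomorphic difference of the two sections. This gives
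\[
\sup_{D'}|w-\bar w|^2\ll\int_DP^*\omega .
\]
Now cover a lift of the loop $\gamma$ by finitely many discs $D'$, replace $P$ by $\sigma P$, and average over $\sigma$. By \eqref{eq:area}, we obtain $\beta_0\gamma\approx\rho(\gamma)\beta_0$.

\emph{In the cusp.} Put $\psi=\psi_P$. Let $\mu(T)$ and $\ell(T)$ be the means, on the segment $[0,n]+iT$, of
\[
{}^{\mathsf t}(\im\psi)(\im\Omega)^{-1}\im\psi\qquad\text{and}\qquad\|\im\psi\|^2 .
\]
Then $\mu(T)$ is comparable to $\ell(T)/T$. The function $\ell$ is non-increasing, because $\psi$ is holomorphic in $t^{1/n}$. So $\mu$ tends to $0$, and there is $T_1$, independent of $P$ and $n$, such that $\mu(T_1)\leq\mu(T_0)/2$.

Translation by a section with constant Betti coordinates preserves $\omega$. Hence $\mu''$ is, up to a constant, the mean density of $P^*\omega$ on the segment. Thus $\mu$ is convex and $|\mu'|\leq E(P):=\int_{T_0}^\infty\mu''$. It follows that
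\[
\ell(T_0)\ll\mu(T_0)\leq2\big(\mu(T_0)-\mu(T_1)\big)\ll E(P).
\]

Each coordinate of $\psi$ is purely imaginary at $t=0$, so its square has non-positive mean on every segment. The mean of $\|\psi\|^2$ on $[0,n]+iT$ is therefore at most $2\ell(T)$. The mean value inequality on the discs of radius $1/2$ about the points $\tau_0+j$ now yields
\[
\frac1n\sum_{j=0}^{n-1}|\beta_0(u^jP)-\beta(u^jP)|^2\ll\frac1n\sum_{j=0}^{n-1}\|\psi(\tau_0+j)\|^2\ll E(P).
\]
Finally $\int_GE(\sigma P)\,d\sigma\ll\hh(P)$ by \eqref{eq:area}, so $\beta_0\approx\beta$.
\end{proof}

In particular, for each fixed $\gamma$,
\begin{equation}\label{eq:conj}
N_\gamma\beta\approx\rho(\gamma)\,\xi\,\gamma^{-1}.
\end{equation}

\subsection{The $p$-adic discs}\label{par:discs}
Choose a finitely generated ring $\mathcal O$, smooth over $\Z$ and with fraction field $k_0$, over which the data spread out. We require that $B\setminus B^o$ be \'etale over $\mathcal O$, that $t$ be a parameter along $v$, and that the fiber along $v$ be a split torus. The entries of $e(\widetilde\Omega)$ and the $f_i$ then lie in $\mathcal O((t))^\times$.

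For each prime $p$, embed $k_0$ in a finite extension $k_p$ of $\Q_p$, and extend this to an embedding $k\subset\C_p$. For all but finitely many $p$, which we call {\bf good}, we can take $k_p$ unramified with $\mathcal O$ inside its ring of integers. We make this choice.

We work with Berkovich spaces over $\C_p$ and put $T=-\log|t|$. There is $T_p\geq1$ such that $t$ is a coordinate on a punctured disc $\Delta=\{T>T_p\}\subset B^o$ around $v$, and such that over $\Delta$ the series of \S\ref{par:unif} converge and uniformize $A$ and the $Q_l$. For good $p$ this follows by base change from $\mathcal O[[t]]$, and we take $T_p=1$. For the other primes, map $B$ to a toroidal compactification over $\Z$ of the moduli stack. A small disc around $v$ reduces to a single point of the totally degenerate locus, and the completion along this locus carries Mumford's family \cite[Theorem IV.5.7]{FC}.

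On $\Delta$ we have $Y:=-\log|q|=TS+Y_0$, where $Y_0$ is a constant matrix that vanishes for good $p$. After increasing the remaining $T_p$, the eigenvalues of $Y$ are comparable to $T$. Let $\zeta_T\in\Delta$ be the Gauss point of radius $e^{-T}$.

Let $\mathcal C$ be the component of $C_n|_\Delta$ that contains the branch given by our Puiseux embedding, and let $J\subset G_n$ be its stabilizer. By \eqref{eq:phi}, the multiplicative coordinates of the $n$-division points are roots of unity times monomials in the $f_i^{1/n}$. So $\mathcal C$ is dominated by a component of the Kummer cover defined by these roots. The substitution $f_i^{1/n}\mapsto e(\kappa_i/n)f_i^{1/n}$ acts on division points as $\su(\sum\kappa_iX_i)$. In particular, $J$ is abelian.

\begin{lem}\label{lem:wild}
There is $m\geq1$ such that, for every $p$ and every $X\in m\widetilde\cR\otimes\Z_p$, we have $\su(X)\in G$. Moreover, for every $n$, this element lies in $J$ and fixes all points of $\mathcal C$ above $\zeta_{2T_p}$ and $\zeta_{3T_p}$.
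\end{lem}

\begin{proof}
Let $T$ be $2T_p$ or $3T_p$, and let $\mathcal H$ be the completed residue field of $\zeta_T$. The derivation $\partial=t\,d/dt$ has norm at most $1$ on $\mathcal H$. So if $\prod f_i^{a_i}$ is a $p^j$-th power in $\mathcal H$, then
\[
\Big|\sum a_i\,\partial f_i/f_i\Big|_{\zeta_T}\leq p^{-j}.
\]
By Lemma~\ref{lem:indep}, the power series $\partial f_i/f_i=\varphi_i'$ are linearly independent. Their coefficients of degree at most some $d$ therefore have a non-zero $r\times r$ minor. Cramer's rule gives $\max|a_i|_p\leq c_pp^{-j}$ for a constant $c_p$. For large $p$ the coefficients are integral and the minor is a unit, so we can take $c_p=e^{3d}<p$. Hence there is $m$ such that $p^j$ divides every $ma_i$, for all $p$ and $j$.

By Kummer theory, the image in $\hZ^r$ of the absolute Galois group of $\mathcal H$ contains $m\Z_p^r$. This image maps onto the stabilizer in $J$ of a point above $\zeta_T$. Since $J$ is abelian, all these points have the same stabilizer.
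\end{proof}

\subsection{The $p$-adic monodromy}

\begin{thmC}
With $m$ as in Lemma~\ref{lem:wild}, we have $\xi\,\su(X)\approx\xi$, uniformly in $p$ and in $X\in m\widetilde\cR\otimes\Z_p$.
\end{thmC}

\begin{proof}
Fix $p$ and $n$. Take a $G_n$-invariant skeleton of the punctured curve $C_n|_{B^o}$ whose vertices include the points above the boundary of $\Delta$. Let $\Sigma$ be its part in $\mathcal C$. This is a finite metric graph, with a ray going to each point above $v$.

We call a continuous, piecewise smooth function on $\Sigma$ \emph{balanced} if its outgoing derivatives sum to zero at each vertex. If $f$ is an invertible analytic function, then $\log|f|$ is balanced and affine on edges \cite[\S5]{BPR}. This applies to $T$. The edges with $T'\neq0$ lie above the ray $\{\zeta_T\}$, and on them $|T'|$ is the local degree of $\mathcal C\to\Delta$. Here primes denote derivatives along edges.

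A point $P\in A(K_n)$ lifts locally on $\mathcal C$ to a $g$-tuple of invertible functions. Let $w$ be $-\log|\cdot|$ of such a lift; it is balanced and affine on edges. The function $y=Y^{-1}w$ is well defined modulo $\Z^g$ and additive in $P$. Its limits along the rays are the values $y(\lambda P)$ for $\lambda\in J$. From $Yy=w$ we see that $y$ is balanced and that
\begin{equation}\label{eq:ode}
y''=-2T'\,Y^{-1}Sy'.
\end{equation}
Define a non-negative quadratic form by
\[
E(P)=\frac1{|J|}\int_\Sigma{}^{\mathsf t}y'\,Y\,y' .
\]

\emph{The height bounds $E$.} The locally defined function $\Phi=\frac12{}^{\mathsf t}wY^{-1}w$ is balanced, and $\Phi''={}^{\mathsf t}y'Yy'$. The projective embedding by $L$ is given by theta functions $\vartheta_i$ without common zero. The difference $\log\max_i|\vartheta_i|-4\Phi$ is invariant under the periods, so it is bounded over every compact subset of $\Delta$.

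Evaluate this difference on the section $jP$. The Laplacian of $\log\max_i|\vartheta_i|$ on the skeleton is the retraction of a general hyperplane section. It is thus positive, and its total mass over all components of $C_n|_\Delta$ is at most the degree of the map from $C_n$ to projective space defined by $jP$. Integrate against a compactly supported test function, divide by $j^2$ and let $j\to\infty$. We obtain
\begin{equation}\label{eq:padicenergy}
\int_GE(\sigma P)\,d\sigma\ll\hh(P),
\end{equation}
with a constant that does not depend on $p$.

\emph{The form $E$ controls the limits of $y$.} Put $\phi(y)=\sum_i\sin^2(\pi y_i)$. Let $R\in A(K_n)$ be a point whose function $y$ vanishes above $\zeta_{2T_p}$ and $\zeta_{3T_p}$. We claim that
\begin{equation}\label{eq:limit}
\frac1{|J|}\sum_{\lambda\in J}\phi(y(\lambda R))\ll E(R)+E(R)^{1/2}.
\end{equation}
The function $\Psi=T\phi(y)$ is balanced, and \eqref{eq:ode} gives
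\[
\Psi''=T\,D^2\phi(y',y')+2T'\,D\phi\big(Y^{-1}Y_0\,y'\big).
\]
So $|\Psi''|\ll T\|y'\|^2+|T'|\,T^{-1}\|y'\|$. Since $\int_\Sigma T'^2T^{-3}=|J|\int_{T_p}^\infty T^{-3}dT$, the Cauchy--Schwarz inequality gives
\[
\frac1{|J|}\int_\Sigma|\Psi''|\ll E(R)+E(R)^{1/2}.
\]

Let $\mu(T)$ be the mean of $\Psi$ on the fiber of $\mathcal C$ above $\zeta_T$, weighted by local degrees. For all but finitely many $T$, the number $|J|\mu'(T)$ is the sum over this fiber of the derivatives of $\Psi$ in the direction of increasing $T$. As $\Psi$ is balanced, the total variation of $\mu'$ is at most $|J|^{-1}\int_\Sigma|\Psi''|$. But $\mu$ vanishes at $2T_p$ and at $3T_p$, so $|\mu'|$ obeys the same bound everywhere. The left side of \eqref{eq:limit} is $\lim_{T\to\infty}\mu(T)/T$, which proves the claim.

\emph{Conclusion.} By Lemma~\ref{lem:wild}, the claim applies to $R=(\su(X)-1)\sigma P$ for every $\sigma\in G$. The element $\su(X)$ commutes with $J$. Averaging \eqref{eq:limit} over $\sigma$ and using \eqref{eq:padicenergy}, we find
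\[
\int_G\phi\big(y(\su(X)\sigma P)-y(\sigma P)\big)\,d\sigma\ll\hh(P)+\hh(P)^{1/2}.
\]
The theorem follows, because $|\xi|^2\ll\phi(y)$.
\end{proof}

\section{Homotheties and unipotent subgroups}

In this section $s=0$, so $K_\infty=K(\tors)$ and $\rho$ is injective on $G$. Consequently, an element of $\Pi$ that acts on $\tors$ by a scalar commutes with $G$.

\subsection{Identities that hold for most conjugates}
For homomorphisms $\alpha,\alpha'$ with values in the torsion subgroup of $\T$, we write $\alpha\simeq\alpha'$ if, for all $P$,
\[
\mathrm{meas}\{\sigma\in G:\alpha(\sigma P)\neq\alpha'(\sigma P)\}\ll\hh(P)^{1/4}.
\]
This relation has the compatibilities of $\approx$. Unlike $\approx$, it is also preserved by multiplication by any element of $\hZ$.

The mean of $|\cdot|$ on a non-zero finite subgroup of $\T$ is at least $1/5$. Averaging over $j$, we conclude that
\begin{equation}\label{eq:upgrade}
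j\alpha\approx j\alpha'\ \text{ uniformly in }j\in\hZ\quad\Longrightarrow\quad\alpha\simeq\alpha'.
\end{equation}

\subsection{Homotheties}
We say that $b\in\Z_p\subset\hZ$ is {\bf admissible} if $a=1+b$ is a unit of $\hZ$.

\begin{pro}\label{pro:homothety}
There is $m\geq1$ such that, for every prime $p$ and every admissible $b\in m\Z_p$, some $\theta_a\in\Pi$ satisfies
\[
\rho(\theta_a)=a\qquad\text{and}\qquad m\,\xi\,\theta_a\simeq a\,m\,\xi .
\]
\end{pro}

We first describe the automorphisms of the constants that we need.

\begin{lem}\label{lem:delta}
Given $m_1$, there is $m_2$ with the following property. For every $p$ and every admissible $b\in m_2\Z_p$, there are $\delta\in\Gal(k/k_0)$ and $X_\delta\in m_1\cR\otimes\Z_p$ such that
\[
\rho(\delta)(x,y)=(ax+b\,\Omega_{\gamma_0}y+X_\delta y,\;y).
\]
\end{lem}

\begin{proof}
Suppose that $\delta$ has cyclotomic character $a$ and multiplies $f_i^{1/n}$ by $e(\kappa_i/n)$ for all $n$. By \eqref{eq:phi}, the formula holds with $X_\delta=\sum\kappa_iX_i$. The $\kappa_i\in\hZ$ are determined by the action of $\delta$ on the roots of the leading coefficients of the $f_i$.

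If $p$ is good and does not divide $m_1$, take $\delta$ in the inertia group of $k_p$. This group fixes the roots of units of order prime to $p$, and its cyclotomic character maps onto $\Z_p^\times$.

For each of the finitely many other primes, use the wild inertia group of $k_p$, which fixes all roots of order prime to $p$ of elements of $k_p$. On an open subgroup we have $\kappa_i\in m_1\Z_p$, and the cyclotomic image of this subgroup is open in $\Z_p^\times$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:homothety}]
Fix a finite set $\Xi\ni\gamma_0$ of transverse elements such that the $\Omega_{\gamma_0}-\Omega_\gamma$, for $\gamma\in\Xi$, span $\cR\otimes\Q$. Let $b\in\Z_p$ be admissible and divisible by a suitable fixed integer. Take $\delta$ from Lemma~\ref{lem:delta}, with $m_1$ the integer of Theorem~C. For $\gamma\in\Xi$, put
\[
\eta_\gamma=\gamma\cdot\su\big(b(\Omega_{\gamma^{-1}}-\Omega_{\gamma_0})-X_\delta\big)\,\delta\cdot\gamma^{-1}\in\Pi .
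\]
The middle factor acts by $(x,y)\mapsto(ax+b\,\Omega_{\gamma^{-1}}y,y)$. This map is multiplication by $a$ on $W$ and the identity on $W_{\gamma^{-1}}$. So $\rho(\eta_\gamma)$ is multiplication by $a$ on $W_\gamma$ and the identity on $W$:
\begin{equation}\label{eq:eta}
\rho(\eta_\gamma)(x,y)=(x-b\,\Omega_\gamma y,\;ay).
\end{equation}
As $\rho$ is injective on $G$, this gives $u^j\eta_\gamma=\eta_\gamma u^{aj}$ for all $j\in\hZ$.

By \eqref{eq:conj}, Theorem~C and \eqref{eq:decomp}, we have $N_\gamma\beta\eta_\gamma\approx N_\gamma\beta$. Using \eqref{eq:exact} twice, we get, uniformly in $j\in\hZ$,
\[
jN_\gamma\xi\eta_\gamma=N_\gamma\beta(u^j-1)\eta_\gamma=N_\gamma\beta\eta_\gamma(u^{aj}-1)\approx N_\gamma\beta(u^{aj}-1)=jaN_\gamma\xi .
\]
By \eqref{eq:upgrade}, $N_\gamma\xi\eta_\gamma\simeq aN_\gamma\xi$. Since $\gamma$ is transverse, $N_\gamma$ has finite kernel on $W/(W\cap\Lambda)$. So there is $m_3$ such that
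\begin{equation}\label{eq:semi}
m_3\,\xi\,\eta_\gamma\simeq a\,m_3\,\xi\qquad(\gamma\in\Xi).
\end{equation}

Next we strengthen Theorem~C from $\approx$ to $\simeq$. All the $\eta_\gamma$ have the same image in $\Pi/G$, so $\eta_{\gamma_0}^{-1}\eta_\gamma$ lies in $G$. By \eqref{eq:eta} it equals $\su(b(\Omega_{\gamma_0}-\Omega_\gamma))$, and by \eqref{eq:semi} it preserves $m_3\xi$ in the sense of $\simeq$. If an integer $m'$ is divisible by $6$, every element of $m'\Z_p$ is a sum of two admissible elements of $m'\Z_p$. Taking products of at most $2|\Xi|$ such elements of $G$, we find $m_4$ such that
\begin{equation}\label{eq:strong}
m_3\,\xi\,\su(X)\simeq m_3\,\xi\qquad(X\in m_4\cR\otimes\Z_p).
\end{equation}

Finally, apply Lemma~\ref{lem:delta} again, now with $m_1=m_4$. When $b$ is divisible by a larger fixed integer, this gives $\delta'$ with $X_{\delta'}\in m_4\cR\otimes\Z_p$. Put
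\[
\theta_a=\su(-X_{\delta'})\,\delta'\,\eta_{\gamma_0}.
\]
Then $\rho(\theta_a)=a$ by \eqref{eq:eta}. By \eqref{eq:strong}, \eqref{eq:decomp} and \eqref{eq:semi},
\[
m_3\xi\theta_a\simeq m_3\xi\delta'\eta_{\gamma_0}=m_3\xi\eta_{\gamma_0}\simeq am_3\xi .
\]
Any sufficiently divisible multiple $m$ of $m_3$ has the required property.
\end{proof}

\subsection{Bounded generation}

\begin{lem}\label{lem:bounded}
Given $m_1$, there are a finite set $\Xi\subset\pi_1$ and integers $m_2$ and $\ell$ with the following property. For a prime $p$, let $G^{(p)}$ be the closed normal subgroup of $G$ generated by the $u^j$ with $j\in m_2\Z_p$. Then every element of $G^{(p)}$ is a product of $\ell$ elements $u_\gamma^j$, with $\gamma\in\Xi$ and $j\in m_1\Z_p$.
\end{lem}

\begin{proof}
Identify $G$ with $\rho(G)$. For $j\in\Z_p$, the element $u_\gamma^j=1+jN_\gamma$ lies in the factor $\GL(\Lambda\otimes\Z_p)$.

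The span of the $N_\gamma$ is stable under conjugation by each $u_\gamma$, so it is a Lie algebra. It is the Lie algebra of the connected $\Q$-group $\mathbf H$ generated by the one-parameter groups $1+jN_\gamma$. Choose a basis $N_{\gamma_1},\dots,N_{\gamma_d}$ of it, and let $\Xi=\{\gamma_1,\dots,\gamma_d\}$. The map
\[
\mathbf A^d\to\mathbf H,\qquad(j_i)\mapsto\textstyle\prod_i(1+m_1j_iN_{\gamma_i})
\]
is \'etale at $0$. So the image of $\Z_p^d$ has positive measure in $\mathbf H(\Z_p)$ for every $p$.

For large $p$, the reduction of this map is \'etale at $p^d/2$ points of $\mathbf F_p^d$ or more, and its fibers on this set have bounded size. Also $|\mathbf H(\mathbf F_p)|\ll p^d$. By Hensel's lemma, the measure of the image is at least $1/M$ for some integer $M$ independent of $p$.

Let $D$ be the union of this image and its inverse. If $D^{3i+1}\neq D^{3i}$, then $D^{3i+2}$ contains a translate of $D$ that is disjoint from $D^{3i-1}$. Hence $D^{3M}$ is a closed subgroup of $\mathbf H(\Z_p)$, and its index is at most $M$. It therefore contains all $M!$-th powers. In particular it contains $1+j\sigma N\sigma^{-1}$ for all $\sigma\in G$ and $j\in M!\,\Z_p$, since $\pi_1$ is dense in $G$. We take $m_2=M!$ and $\ell=3Md$.
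\end{proof}

\section{Proof of Theorem~A}

Let $P\in A(K(\sat))$, and choose $n$ such that $P\in A(K_n)$. We assume that $\epsilon=\hh(P)^{1/4}$ is smaller than a constant that does not depend on $P$, and we show that $P\in\sat$.

\subsection{Rank zero}\label{par:rankzero}
Here $s=0$. Let $m$ be as in Proposition~\ref{pro:homothety}; we may assume that $6$ divides $m$. Apply Lemma~\ref{lem:bounded} with $m_1=m^2$.

Fix a prime $p$. Let $b\in\Z_p$ be equal to $m$ if $p\mid m$, and to $2$ otherwise. Then $b\Z_p=m\Z_p$, and both $b$ and $-b$ are admissible. By Proposition~\ref{pro:homothety},
\[
m\,\xi\,(\theta_{1+b}+\theta_{1-b}-2)\simeq0 .
\]
The homotheties commute with $G$, so Lemma~\ref{lem:gubler} applies to the point $m(\theta_{1+b}+\theta_{1-b}-2)P$. This point is therefore torsion. By \eqref{eq:convex}, so is $(\theta_{1+b}-1)P$.

Choose $R_p\in A[p^\infty]$ such that $bR_p$ is the $p$-primary part of $(\theta_{1+b}-1)P$, and put $P_p=P-R_p$. Then $R'=(\theta_{1+b}-1)P_p$ is a torsion point of order prime to $p$. Proposition~\ref{pro:homothety}, applied to the point $P_p$, gives
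\[
m\,\xi(\sigma R')=b\,m\,\xi(\sigma P_p)
\]
for all $\sigma$ outside a set of measure $\ll\epsilon$. The left side has order prime to $p$ and the right side has order a power of $p$, so both vanish. For these $\sigma$ we thus have $j\xi(\sigma P_p)=0$ for all $j\in m^2\Z_p$.

Theorem~B and \eqref{eq:exact} give $\beta(u_\gamma^j-1)\approx\rho(\gamma)\,j\xi\,\gamma^{-1}$. Consequently
\begin{equation}\label{eq:almostfixed}
\int_G|\beta((\lambda-1)\sigma P_p)|\,d\sigma\ll\epsilon
\end{equation}
for $\lambda=u_\gamma^j$, with $\gamma\in\Xi$ and $j\in m^2\Z_p$. By Lemma~\ref{lem:bounded} and the triangle inequality, \eqref{eq:almostfixed} holds for every $\lambda\in G^{(p)}$. Integrate it over $\lambda$. Since $G^{(p)}$ is normal in $G$, we get
\[
\int_{G^{(p)}}\int_G|\xi(\sigma(\lambda-1)P_p)|\,d\sigma\,d\lambda\ll\epsilon .
\]
By Lemma~\ref{lem:gubler}, the stabilizer of $m_0P_p$ in $G^{(p)}$ has measure greater than $1/2$. So $G^{(p)}$ fixes $m_0P_p$. The bound required on $\epsilon$ did not depend on $p$.

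The group $G^{(p)}$ acts trivially on torsion points of order prime to $p$; in particular it fixes $P$ when $p\nmid n$. Hence the point
\[
P'=m_0\Big(P-\sum_{p\mid n}R_p\Big)
\]
is fixed by every $G^{(p)}$, and so by every conjugate of $u^{m_2}$. By \eqref{eq:exact}, $\xi(\sigma m_2P')=0$ for all $\sigma\in G$. A last application of Lemma~\ref{lem:gubler} shows that $m_2P'$ is torsion, and therefore $P$ is torsion.

\subsection{The general case}
For $\kappa\in(\Lambda\otimes\hZ)^s$, let $[\kappa]$ be the permutation of the division points that fixes $\tors$ and adds $\kappa_l/j$ to $Q_l/j$ for all $j\geq1$. Every element of $\Gal(K_\infty/K(\tors))$ has this form, and $\sigma[\kappa]\sigma^{-1}=[\rho(\sigma)\kappa]$ for $\sigma\in G$.

Fix a prime $p$. With $m$ as in Theorem~C, put $H_\gamma=m((W_\gamma\cap\Lambda)\otimes\Z_p)^s$. For $\kappa\in H_1$ we have $[\kappa]=\su(0,\kappa)$. So Lemma~\ref{lem:wild}, Theorem~C and \eqref{eq:conj} show, for each fixed $\gamma$, that
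\begin{equation}\label{eq:kummer}
[\kappa]\in G\quad\text{and}\quad N_\gamma\beta[\kappa]\approx N_\gamma\beta\qquad(\kappa\in H_\gamma).
\end{equation}

\subsubsection{The Kummer group moves $P$ by torsion points}
By Lemma~\ref{lem:span}(1), there are $\gamma_2$ and $\gamma_3$ such that $W$, $W_{\gamma_2}$ and $W_{\gamma_3}$ are pairwise complementary. Choose a multiple $m_1$ of $m$ such that $H=m_1(\Lambda\otimes\Z_p)^s$ lies in both $H_1+H_{\gamma_2}$ and $H_1+H_{\gamma_3}$, for all $p$.

Let $\kappa\in H$, and let $\kappa'\in H_{\gamma_2}$ and $\kappa''\in H_{\gamma_3}$ be congruent to $\kappa$ modulo $H_1$. These elements commute, so \eqref{eq:kummer} gives
\[
\xi([\kappa]-1)^2\approx N\beta([\kappa']-1)([\kappa'']-1).
\]
By \eqref{eq:kummer} again, the right side becomes $\approx0$ if $N$ is replaced by $N_{\gamma_2}$ or by $N_{\gamma_3}$. The kernels of these two matrices meet in $0$, so $m_2N=M_2N_{\gamma_2}+M_3N_{\gamma_3}$ for some $m_2$ and some integer matrices $M_2$, $M_3$. Hence $m_2\xi([\kappa]-1)^2\approx0$.

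Integrate over $\kappa$. Since $H$ is stable under $\rho(G)$, we obtain
\[
\int_H\int_G\big|\xi\big(\sigma\,m_2([\kappa]-1)^2P\big)\big|\,d\sigma\,d\kappa\ll\epsilon .
\]
By Lemma~\ref{lem:gubler} and \eqref{eq:convex}, the point $([\kappa]-1)P$ is torsion for a set of $\kappa\in H$ of measure greater than $1/2$. This set is a subgroup, so it is all of $H$. We thus get a continuous homomorphism
\[
\chi\colon(\Lambda\otimes\Z_p)^s\to A[p^\infty],\qquad\chi(\kappa)=([m_1\kappa]-1)P,
\]
which we view as an element of $\Hom(\Lambda^s,\Lambda)\otimes\Q_p/\Z_p$. The corresponding homomorphism for $\sigma P$ is $\chi^\sigma=\rho(\sigma)\chi\rho(\sigma)^{-1}$.

\subsubsection{The homomorphism $\chi$ comes from $\sat$}
Put
\[
\cE=\{\alpha\in\Hom(A^s,A):\alpha(Q)\in\sat\},
\]
so that $\sat$ is the divisible hull of $\cE(Q)$. Let $\Lambda_0\subset\Lambda^s$ be the common kernel of the elements of $\cE$. Since $\End(A)\otimes\Q$ is semisimple, $\cE$ consists of all $\alpha\in\Hom(A^s,A)$ that vanish on $\Lambda_0$. By Lemma~\ref{lem:span}(3), there is a finite set $\Xi\subset\pi_1$ such that $\cE$ is the solution set, in $\Hom(\Lambda^s,\Lambda)$, of the linear system
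\begin{equation}\label{eq:system}
\alpha|_{\Lambda_0}=0,\qquad N_\gamma\alpha|_{(W_\gamma\cap\Lambda)^s}=0\quad(\gamma\in\Xi).
\end{equation}

Every $\chi^\sigma$ satisfies the first equation. Indeed, for $\kappa\in\Lambda_0\otimes\Z_p$ the element $[m_1\kappa]$ fixes $K(\sat)$, and $\sigma P$ is defined over this field.

For $\gamma\in\Xi$, \eqref{eq:kummer} shows that the mean of $|N_\gamma\chi^\sigma(\kappa)|$, over $\sigma\in G$ and $\kappa\in((W_\gamma\cap\Lambda)\otimes\Z_p)^s$, is $\ll\epsilon$. For a fixed $\sigma$, the mean over $\kappa$ is either $0$ or at least $1/5$. So some $\chi^\sigma$ satisfies all the equations \eqref{eq:system}.

The system has integer coefficients and does not depend on $p$. If $m_3$ is the product of its non-zero elementary divisors, then $m_3\chi^\sigma\in\cE\otimes\Q_p/\Z_p$. The elements of $\cE$ commute with $\rho(\sigma)$, so the same holds for $m_3\chi$.

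Write $m_3\chi=m_1\alpha/p^j$ with $\alpha\in\cE$, and put $Q^{(p)}=\alpha(Q/p^j)\in\sat$. Then $m_3P-Q^{(p)}$ is fixed by $H$. Moreover, $Q^{(p)}$ is fixed by $[\kappa]$ whenever the $p$-component of $\kappa$ is zero.

\subsubsection{Conclusion}
Do this for every prime $p\mid n$, and put $Q'=\sum_{p\mid n}Q^{(p)}\in\sat$. The point $P'=m_3P-Q'$ is fixed by $[\kappa]$ for all $\kappa\in m_1(\Lambda\otimes\hZ)^s$. In other words,
\[
P'\in A(K'(\tors)),\qquad\text{where } K'=K_{m_1}.
\]
The field $K'$ does not depend on $P$. By \S\ref{par:rankzero}, applied over $K'$, there is $c'>0$ such that every point of $A(K'(\tors))$ of height less than $c'$ is torsion.

The group $\cE(Q)\subset A(K)$ maps onto a lattice in $\sat\otimes\R$. By the pigeonhole principle, there are $Q''\in\cE(Q)$ and an integer $j\geq1$, bounded independently of $P$, such that $\hh(jQ'-Q'')<c'/4$. The point
\[
jP'+Q''=jm_3P-(jQ'-Q'')
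\]
is defined over $K'(\tors)$, and its height is less than $c'$ when $\epsilon$ is small enough. So it is torsion. It follows that $jm_3P\in\sat$, and hence $P\in\sat$. \qed

\begin{thebibliography}{99}

\bibitem{Amo} F. Amoroso, \emph{On a conjecture of G. R\'emond}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 15 (2016), 599--608.

\bibitem{ADZ} F. Amoroso, S. David and U. Zannier, \emph{On fields with Property (B)}, Proc. Amer. Math. Soc. 142 (2014), 1893--1910.

\bibitem{AD} F. Amoroso and R. Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory 80 (2000), 260--272.

\bibitem{AZ} F. Amoroso and U. Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 29 (2000), 711--727.

\bibitem{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

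\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. 605 (2013), 93--121.

\bibitem{BS} M. Baker and J. H. Silverman, \emph{A lower bound for the canonical height on abelian varieties over abelian extensions}, Math. Res. Lett. 11 (2004), 377--396.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{CGHX} S. Cantat, Z. Gao, P. Habegger and J. Xie, \emph{The geometric Bogomolov conjecture}, Duke Math. J. 170 (2021), 247--277.

\bibitem{CD} S. Checcoli and G. A. Dill, \emph{New evidence for R\'emond's generalisation of Lehmer's conjecture}, arXiv:2506.18776.

\bibitem{CDPT} A. Conti, I. Del Corso, A. Plessis and L. Terracini, \emph{Small points in radical extensions of number fields}, arXiv:2607.29208.

\bibitem{Del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete Groups in Geometry and Analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

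\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of Abelian Varieties}, Springer, 1990.

\bibitem{FJ} G. Frey and M. Jarden, \emph{Approximation theory and the rank of abelian varieties over large algebraic fields}, Proc. London Math. Soc. 28 (1974), 112--128.

\bibitem{Gub} W. Gubler, \emph{The Bogomolov conjecture for totally degenerate abelian varieties}, Invent. Math. 169 (2007), 377--400.

\bibitem{Hab} P. Habegger, \emph{Small height and infinite nonabelian extensions}, Duke Math. J. 162 (2013), 2027--2076.

\bibitem{Lan} S. Lang, \emph{Fundamentals of Diophantine Geometry}, Springer, 1983.

\bibitem{Loo} N. R. Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, arXiv:2404.06981.

\bibitem{LS} N. R. Looper and J. H. Silverman, \emph{A Lehmer-type height lower bound for abelian surfaces over function fields}, arXiv:2108.09577.

\bibitem{Mok} N. Mok, \emph{Aspects of K\"ahler geometry on arithmetic varieties}, Proc. Sympos. Pure Math. 52, Part 2 (1991), 335--396.

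\bibitem{Pot} L. Pottmeyer, \emph{Fields generated by finite rank subgroups of $\overline{\Q}^*$}, arXiv:1910.11636.

\bibitem{Rem} G. R\'emond, \emph{G\'en\'eralisations du probl\`eme de Lehmer et applications \`a la conjecture de Zilber--Pink}, Panor. Synth\`eses 52 (2017), 243--284.

\bibitem{Sil} J. H. Silverman, \emph{A Lehmer-type lower bound for the canonical height on elliptic curves over function fields}, arXiv:2402.14771.

\bibitem{Ste} J. Stepr\=ans, \emph{A characterization of free abelian groups}, Proc. Amer. Math. Soc. 93 (1985), 347--349.

\bibitem{XY} J. Xie and X. Yuan, \emph{Geometric Bogomolov conjecture in arbitrary characteristics}, Invent. Math. 229 (2022), 607--637.

\end{thebibliography}

\end{document}
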